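\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{{\bf 1}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Symmetry for the semilinear one-phase problem]{One-dimensional symmetry for stable and finite index solutions of the semilinear one-phase problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
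We study positive entire solutions of the combustion equation $\Delta u=\beta(u)$, whose large scale limit is the one-phase problem of Alt and Caffarelli. We prove that stable solutions are one-dimensional when $n\le 6$, and monotone solutions when $n\le7$. For $3\le n\le 6$ the same holds for solutions of finite Morse index with an unbounded interface, a statement which is false for the free boundary problem itself. The main step is that, for $3\le n\le 9$, no solution of finite index blows down to $|x\cdot e|$. The last two dimensions in each symmetry result also use the recent classification of stable one-phase cones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{DET}, David, Engelstein and Toro showed that the regularity theory of Alt and Caffarelli \cite{AC} for the functional
\[
J(u)=\int|\nabla u|^2+\1_{\{u>0\}}
\]
survives when $J$ is perturbed, provided that a form of minimality is kept. They also stressed that, since $J$ is not convex, its critical points need not behave like its minimizers. Here we perturb the functional and give up minimality at the same time. The perturbation is the classical one from flame propagation \cite{BCN}, where the characteristic function is smoothed out, and we only keep some control on the second variation.

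Let $\beta\in C^\infty([0,\infty))$ be such that
\begin{equation}\label{H1}
\beta>0\text{ on }(0,1),\qquad \beta=0\text{ on }\{0\}\cup[1,\infty),\qquad \beta'(0)>0,\qquad \int_0^1\beta=\frac12 .
\end{equation}
We also assume that, for some $t_0\in(0,1)$ and $c_0>0$,
\begin{equation}\label{H2}
\beta'\le-c_0\beta\quad\text{on }[t_0,1].
\end{equation}
A multiple of $te^{-1/(1-t)}$ is an example. Set $\Phi(t)=2\int_0^t\beta$. The critical points of $\int|\nabla u|^2+\Phi(u)$ solve
\begin{equation}\label{eq}
\Delta u=\beta(u),
\end{equation}
and by a \emph{solution} we always mean a positive solution of \eqref{eq} in $\R^n$. It is \emph{stable} in an open set if
\[
Q(\phi):=\int|\nabla\phi|^2+\beta'(u)\phi^2\ge0
\]
for every Lipschitz $\phi$ with compact support in that set. A solution of finite Morse index is stable outside a compact set. We say that $u$ has an \emph{unbounded interface} if $\{u\le t\}$ is unbounded for some $t<1$. Let $h:\R\to(0,\infty)$ be the increasing solution of $h'=\sqrt{\Phi(h)}$ with $h(t)=t$ for $t\ge1$. The \emph{planar} solutions are the functions $h(x\cdot e+s)$, where $|e|=1$ and $s\in\R$.

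The analogue of De Giorgi's problem asks which solutions are planar. It was studied by Fern\'andez-Real and Ros-Oton \cite{FR}, who treated axially symmetric stable solutions for $n\le5$. Audrito and Serra \cite{AS} settled the case of minimizers, in the dimensions where the minimizing cones for $J$ are flat. For monotone solutions under additional hypotheses, see \cite{AS} and \cite{EFY}. To our knowledge, the case of general stable solutions was open in every dimension $n\ge3$.

Let $n^*$ be the first dimension in which $J$ has a non-flat stable cone with an isolated singularity (Definition \ref{d:n*}). By \cite{CJK}, \cite{JS} and \cite{DJ}, $5\le n^*\le7$. The preprint \cite{O} gives $n^*=7$; see \cite[Theorem 3]{F}. We prove that
\begin{itemize}
\item if $3\le n<n^*$, a solution which is stable outside a compact set and has an unbounded interface is planar (Theorem \ref{t:main});
\item if $n<n^*$, a stable solution is constant or planar (Corollary \ref{c:stable});
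\item if $n\le n^*$, a solution with $\partial_nu>0$ is planar (Corollary \ref{c:mono}).
\end{itemize}
No growth, symmetry or topological condition is imposed. The unbounded interface cannot be omitted from the first statement, because radial solutions with $u(0)$ small are harmonic outside a ball.

The difficulty is that, without minimality, $u$ may look at large scales like the \emph{wedge} $|x\cdot e|$, which is a stable critical point of $J$. Most of the paper is devoted to Theorem \ref{t:wedge}, which says that this never happens if $3\le n\le9$ and $u$ is stable outside a compact set. That theorem does not use any classification of cones.

\begin{remark}
For the free boundary problem itself, entire classical stable solutions were shown to be one-dimensional in \cite{CFFS} for $n=3$, in \cite{FS} for $n=4$, and in \cite{LZ} for $n=5,6$. Solutions of finite index are studied in \cite{FFS}. We do not use these results, and the two problems really differ near the wedge. Two free boundaries separated by the zero set do not see each other. Thus $(|x_n|-1)_+$ is stable, and the two-ended solution of \cite{LWW} is stable outside a compact set. Two transition layers of \eqref{eq}, on the other hand, attract each other. Formally their distance is governed by the equation $(-\Delta)^{1/2}v=e^v$ in $\R^{n-1}$, whose singular solution is stable exactly when $n\ge10$ (see \cite{R} and \cite{HY}). This is the role played by the Toda system for the Allen--Cahn equation in \cite{WW} and \cite{GWW}, from which we borrow the point of view. Unlike these authors, we never write the layers as graphs.
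\end{remark}

We expect the dimensions above to be optimal, but we do not construct examples. We also do not know whether \eqref{H2} or the condition $\beta'(0)>0$ can be dropped.

The paper is organized as follows. Section \ref{s:prelim} collects consequences of stability and standard facts about rescalings. In Section \ref{s:nondeg} we prove that $u$ grows linearly at every point and scale. In Section \ref{s:hess} we bound the Hessian of $h^{-1}(u)$, and we control the set where $u$ is far from a planar solution by the tilt of $\nabla u$. In Section \ref{s:decay} we show that a solution which blows down to a wedge approaches it at the rate $1/R$. In Section \ref{s:hardy} we show that this contradicts Hardy's inequality when $n\le9$. The symmetry results are deduced in Section \ref{s:sym}. Two computations on harmonic functions are postponed to Section \ref{s:harm}.

\section{Stability and limits of rescalings}\label{s:prelim}

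Unless we say otherwise, $3\le n\le9$ and $u$ is a solution which is stable outside a compact set. Constants may depend on $n$, $\beta$ and $u$, and on fixed parameters such as $\tau$, $L$, $\eps$, but not on centers, radii or directions. We write $B_r=B(0,r)$, and often $\Phi$ for $\Phi(u)$. We start with a version of Modica's inequality \cite{M}.

\begin{lemma}\label{l:modica}
We have $|\nabla u|^2\le\Phi(u)$.
\end{lemma}

\begin{proof}
Since $\beta(t)/t$ is bounded, Harnack's inequality gives $|\nabla u|\le Cu$. If $u\ge1$ everywhere, $u$ is constant. Otherwise, let $u(x)>2$ and let $y$ be a nearest point of $\{u\le1\}$. Harnack's inequality and Hopf's barrier give $u(x)-1\le C|x-y||\nabla u(y)|\le C|x-y|$, and so $|\nabla u(x)|\le C$. Thus $u$ is Lipschitz.

Suppose that $F=\Phi(u)-|\nabla u|^2+\eps u$ has a negative infimum for some $\eps>0$. Then $u$ is bounded along a minimizing sequence. After passing to a limit of translates, the infimum is attained at a point, where $\nabla u\neq0$. There $\nabla F=0$, so $\beta+\eps/2$ is an eigenvalue of $D^2u$. Hence $\Delta F=2\beta^2-2|D^2u|^2+\eps\beta<0$, which is absurd.
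\end{proof}

As is customary for the Allen--Cahn equation (see \cite{I}), we set
\[
\psi=h^{-1}(u),\qquad w=1-|\nabla\psi|^2\in[0,1].
\]
Thus $\Phi w=\Phi-|\nabla u|^2$, and $\psi=u$ where $u\ge1$. Also set $\kappa=\sqrt{\beta'(0)}$ and
\[
b=(\sqrt\Phi)'=\beta/\sqrt\Phi,\qquad a=-\sqrt\Phi\,(\sqrt\Phi)''=b^2-\beta'.
\]
These two functions, which we evaluate at $u$, are smooth on $[0,\infty)$ and vanish on $[1,\infty)$. Moreover $b>0$ on $[0,1)$, $b(0)=\kappa$, and $|a(t)|\le Ct$. Since $h'=\kappa h(1+O(h))$,
\begin{equation}\label{exp}
\Phi(h(s))\ge C^{-1}e^{2\kappa s}\quad\text{for }s\le1 .
\end{equation}
Equation \eqref{eq} becomes
\begin{equation}\label{eqpsi}
\Delta\psi=bw ,
\end{equation}
so $D^2\psi$ is bounded by elliptic regularity.

A \emph{cutoff} at scale $R\ge1$ is a function $\xi(x)=\xi_1((x-x_0)/R)$ with $\xi_1\in C_c^\infty$ fixed. The \emph{standard cutoff} for $B(x_0,R)$ has $\1_{B_1}\le\xi_1\le\1_{B_2}$. Testing \eqref{eq} with $\xi$ and with $(t-u)_+\xi$, we get
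\begin{equation}\label{basic}
\int_{B(x_0,R)}\beta(u)\le CR^{n-1},\qquad\int_{B(x_0,R)\cap\{u<t\}}|\nabla u|^2\le CtR^{n-1}.
\end{equation}

For a unit vector $e$, let $F_e=\nabla u-(\partial_eu)e$ and $\rho_e=|F_e|$, and set
\[
K=|D^2u|^2-|\nabla|\nabla u||^2,\qquad K_e=|\nabla F_e|^2-|\nabla\rho_e|^2 .
\]
The first inequality below is that of Sternberg and Zumbrun \cite{SZ}. The second one is modeled on the tilt inequality for stable minimal hypersurfaces \cite{SS}.

\begin{lemma}\label{l:stab}
For every cutoff $\xi$,
\begin{gather}
\int K\xi^2\le\int|\nabla u|^2|\nabla\xi|^2+C,\qquad\int K_e\xi^2\le\int\rho_e^2|\nabla\xi|^2+C,\label{SZ}\\
\int a\Phi w\,\xi^2\le\int|\nabla\xi|^2+C.\label{stabPhi}
\end{gather}
Here $C$ may depend on $\xi_1$, and $C=0$ if $u$ is stable in $\R^n$.
\end{lemma}

\begin{proof}
First let $u$ be stable. Since $\Delta F_e=\beta'(u)F_e$, an integration by parts gives $Q(\rho_e\xi)=\int\rho_e^2|\nabla\xi|^2-K_e\xi^2$, and similarly for $|\nabla u|$. Since $(\Delta-\beta'(u))\sqrt{\Phi(u)}=a\sqrt\Phi\,w$, we also have $Q(\sqrt\Phi\,\xi)=\int\Phi|\nabla\xi|^2-a\Phi w\xi^2$. In general, we multiply $\xi$ by a fixed smooth function which vanishes near the compact set and equals $1$ outside a ball. This changes each integral by a bounded amount.
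\end{proof}

\begin{defn}
A limit of $u$ is a pair $(U,\chi)$ such that, for some $x_j\in\R^n$ and $r_j\to\infty$, the functions $u_j=r_j^{-1}u(x_j+r_j\,\cdot)$ tend to $U$ locally uniformly, and $\Phi(r_ju_j)\to\chi$ in $L^1_\loc$. It is a blow-down if $x_j=0$.
\end{defn}

The following facts are standard; see \cite{W}. Since $|\nabla\Phi(u)|\le2\beta(u)$, \eqref{basic} shows that a subsequence converges as soon as $u(x_j)/r_j$ is bounded. By a diagonal argument, the class of limits is closed under translations, dilations and convergence. The function $U$ is $1$-Lipschitz and subharmonic. On $\{U>0\}$ it is harmonic, the convergence is smooth, and $\chi=1$. Since $u_j\Delta u_j\to0=U\Delta U$, the gradients converge in $L^2_\loc$. Hence
\begin{equation}\label{stress}
\Div\big((|\nabla U|^2+\chi)I-2\nabla U\otimes\nabla U\big)=0 .
\end{equation}
Since $n\ge3$, the constant in \eqref{SZ} disappears in the limit, and Fatou's lemma gives
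\begin{equation}\label{SZlim}
\int_{\{U>0\}}\big(|D^2U|^2-|\nabla|\nabla U||^2\big)\xi^2\le\int|\nabla U|^2|\nabla\xi|^2\quad\text{for }\xi\in C_c^\infty(\R^n).
\end{equation}
If $U(y)=0$, the Weiss energy
\[
\mathcal W(y,r)=r^{-n}\int_{B(y,r)}(|\nabla U|^2+\chi)-r^{-n-1}\int_{\partial B(y,r)}U^2
\]
is nondecreasing in $r$. It is constant exactly when $U$ is homogeneous (always of degree $1$) about $y$, and then it equals $\int_{B(y,1)}\chi$. The corresponding energy for $(u,\Phi(u))$ is nondecreasing too. So blow-ups of limits at their zeros are homogeneous, blow-downs of $u$ are homogeneous, and all blow-downs have the same \emph{density} $\Theta=\int_{B_1}\chi$.

Finally, a homogeneous limit which vanishes on $\{x\cdot e\le0\}$ is a multiple of $(x\cdot e)_+$. Indeed the nonnegative measure $\Delta U$ has zero integral against $x\cdot e$ on the open hemisphere.

\section{Nondegeneracy}\label{s:nondeg}

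In this section we prove that $u$ grows linearly. For stable solutions of the free boundary problem this is due to Kamburov and Wang \cite{KW}, and the next lemma is in their spirit. Assumption \eqref{H2} is used only in this section, through the inequality
\begin{equation}\label{top}
c_0\int\beta(u)\phi^2\le\int|\nabla\phi|^2+C ,
\end{equation}
which follows from stability when $\phi$ vanishes on $\{u\le t_0\}$ and is a cutoff, possibly multiplied by a fixed bounded Lipschitz function of $u$.

\begin{lemma}\label{l:flux}
For $x\in\R^n$ and $r\ge1$,
\[
\int_{B(x,r)}\beta(u)\le Cr^{n-2}+Cr^{n-3}\Big(\osc_{B(x,16r)}u\Big)^2 .
\]
\end{lemma}

\begin{proof}
All balls are centered at $x$. Call $S$ the right-hand side with $C=1$. Caccioppoli's inequality for the subharmonic function $u$ and \eqref{SZ} give
\[
r^{-1}\int_{B_{8r}}|\nabla u|^2+r\int_{B_{4r}}K\le CS .
\]
Let $\nu=\nabla u/|\nabla u|$. Since $|\Delta u-u_{\nu\nu}|\le\sqrt{nK}$, we have, as in \cite{CFRS},
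\[
\Div(|\nabla u|\nabla u)=|\nabla u|(\Delta u+u_{\nu\nu})\ge2\beta|\nabla u|-|\nabla u|\sqrt{nK}.
\]
Hence $\int_{B_{2r}}\beta|\nabla u|\le CS$. Fix $t_0<t_1<t_2<1$. On $\{u\le t_2\}$ we have $|\nabla u|\le\sqrt\Phi\le C\beta$, so $\int_{B_{2r}\cap\{u\le t_2\}}|\nabla u|^2\le CS$. With the standard cutoff for $B_r$,
\[
\int\beta(u)(t_2-u)_+\xi=\int_{\{u<t_2\}}|\nabla u|^2\xi-\frac12\int(t_2-u)_+^2\Delta\xi\le CS .
\]
This takes care of $\{u\le t_1\}$. For $\{u\ge t_1\}$, use \eqref{top} with $\phi=G(u)\xi$, where $G=0$ on $[0,t_0]$ and $G=1$ on $[t_1,\infty)$.
\end{proof}

We shall use \cite[Theorem 1.2]{CFRS}: if $n\le9$, $f\ge0$ is locally Lipschitz, and $v\in C^2(B_1)$ is a stable solution of $-\Delta v=f(v)$, then $\|v\|_{C^\alpha(B_{1/2})}\le C\|v\|_{L^1(B_1)}$, where $\alpha\in(0,1)$ and $C$ depend only on $n$. It applies to the rescalings of $-u$ on balls where $u$ is stable.

\begin{lemma}\label{l:liouville}
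There is $\eps_0>0$ with the following property. Let $U$ be the locally uniform limit of $r_j^{-1}u(x_j+r_j\,\cdot)$, where $r_j\ge1$, $u$ is stable in $B(x_j,R_j)$, and $R_j/r_j\to\infty$. If $\osc_{B_r}U\le\eps_0r$ for all $r\ge1$, then $U$ is constant.
\end{lemma}

\begin{proof}
Let $M_i$ be the mean of $U$ on $\partial B_{2^i}$, $i\ge0$. Since $U\ge0$ is subharmonic, $\sup_{B_{2^i}}U\le CM_{i+1}$, and Lemma \ref{l:flux} gives
\[
M_{i+1}-M_i\le C2^{i(2-n)}\Delta U(B_{2^{i+1}})\le C+C\eps_0M_{i+6}.
\]
Thus $M_i\le M_0+Ci+(TM)_i$, where $(TM)_i=C\eps_0\sum_{l<i}M_{l+6}$. If $\eps_0$ is small, $T$ maps each of the sequences $2^i$ and $2^{\alpha i/2}$ to at most half of itself. Starting from $M_i\le C2^i$ and iterating, we get $M_i\le C2^{\alpha i/2}$. The H\"older estimate on $B_{2^i}$ passes to $U$, and we let $i\to\infty$.
\end{proof}

\begin{remark}\label{r:interface}
Suppose that $\{u\le t_0\}$ is bounded. Then \eqref{top} gives $\int_{B_r}\Delta u\le Cr^{n-2}$, so $u=O(\log|x|)$. If $u$ is stable in $\R^n$, the H\"older estimate then shows that it is constant. So nonconstant stable solutions, and solutions with a nonzero blow-down, have an unbounded interface.
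\end{remark}

From now on we assume that $u$ has an unbounded interface.

\begin{theorem}\label{t:nondeg}
For each $\tau>0$ there is $c>0$ such that $\sup_{B(x,r)}u\ge cr$ whenever $u(x)\ge\tau$ and $r>0$.
\end{theorem}

\begin{proof}
Pick $t_*\in(t_0,1)$ such that $\{u\le t_*\}$ is unbounded, and set $\Lambda=\{u=t_*\}$. This set is unbounded. Otherwise $u\le t_*$ near infinity, hence everywhere, and then $\Delta u\ge cu$ forces $u=0$. We may assume $\tau<t_*$. The statement is trivial for $r\le1$.

\smallskip
\emph{Step 1: the case when $\tau\le u(x)\le t_*$ and $r\le|x|$.} Set $\theta(x,r)=r^{-1}\osc_{B(x,r)}u$. Since $\Delta u\ge c$ near $x$, we have $\theta(x,1)\ge\eps$ for some fixed $\eps\in(0,\eps_0]$. Suppose that $\theta(x_j,R_j)\to0$, with $1\le R_j\le|x_j|$. Let $r_j\in[1,R_j]$ be the largest radius with $\theta(x_j,r_j)=\eps$. Then $R_j/r_j\to\infty$, and $u$ is stable in $B(x_j,R_j/2)$ for $j$ large. A limit of $r_j^{-1}u(x_j+r_j\,\cdot)$ contradicts Lemma \ref{l:liouville}.

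\smallskip
\emph{Step 2: $\Lambda$ meets $\{R\le|x|\le CR\}$ for every $R\ge1$.} Whenever we take a limit $(U,\chi)$, we may assume that the rescalings of $\Lambda$ converge to a closed set $\Lambda_\infty\subset\{U=0\}$. Let $O$ be a component of its complement. After extracting a subsequence, either $r_ju_j<t_*$ on compact subsets of $O$, and then $U=0$ on $O$, or else $r_ju_j>t_*$ there. In the second case \eqref{top} shows that $U$ is harmonic in $O$, and \eqref{basic} shows that $\chi=1$ in $O$. In both cases, $U>0$ on $O$ or $U\equiv0$ on $O$.

If the claim fails, there are $y_j\in\Lambda$ with $r_j=|y_j|\to\infty$ such that the corresponding blow-down has $\Lambda_\infty\cap B_1=\{0\}$. Then $U$ is homogeneous, vanishes at a point of $\partial B_1$, and is not zero by Step 1. This contradicts the dichotomy on $B_1\setminus\{0\}$.

The theorem now follows for $\tau\le u(x)\le t_*$ and all $r$. Indeed, for $r\le C(1+|x|)$ we use Step 1 or the trivial case. For larger $r$, the ball $B(x,r)$ contains $B(y,|y|)$ for some $y\in\Lambda$ with $|y|\ge r/C$.

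\smallskip
\emph{Step 3: the case when $u(x)>t_*$.} By what we just proved, it is enough to show that $u(x)\ge c\dist(x,\Lambda)$. Otherwise we can take a limit with $r_j=\dist(x_j,\Lambda)\to\infty$ and $U(0)=0$. Then $U=0$ and $\chi=1$ on the component $O$ which contains $0$. We may assume that $-x_j/r_j$ tends to some $o\in\R^n\cup\{\infty\}$. The set $\Lambda_\infty$ is not empty, and by Step 2 it is unbounded if $o$ is finite. So $\partial O\not\subset\{o\}$, and some $y\in\partial O\setminus\{o\}$ lies on the boundary of a ball contained in $O$.

By Step 1, a blow-up of $(U,\chi)$ at $y$ is not zero. It vanishes on a half-space on which its second component equals $1$. So it has the form $(\theta(x\cdot e)_+,1)$ with $\theta>0$, and this violates \eqref{stress}.
\end{proof}

\begin{corollary}\label{c:nondeg}
Let $(U,\chi)$ be a limit. Then $\sup_{B(y,r)}U\ge cr$ for $y\in\overline{\{U>0\}}$ and $r>0$. In the interior of $\{U=0\}$, $u(x_j+r_j\,\cdot)$ tends to $0$ locally uniformly. Blow-downs are not zero.
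\end{corollary}

\section{Integral estimates on the Hessian}\label{s:hess}

We now show that each point where $w$ is not small carries a definite amount of $K_e$. We do this first inside the transition layer, then use it to bound
\[
\E=\Phi(u)|D^2\psi|^2,
\]
and finally return to the points where $u$ is large.

Where $F_e\ne0$ we have $K_e=\rho_e^2|\nabla(F_e/\rho_e)|^2$. So if $K_e=0$ on an open set, $n-2$ independent directional derivatives vanish on a smaller open set. If $K=0$, then $n-1$ of them do. We shall also use the following remark. If a function $K\ge0$ depends only on two variables and $\int K\xi^2\le\int|\nabla\xi|^2$ for all $\xi$, then $K=0$. Indeed, products with wide cutoffs in the other variables give the same inequality in $\R^2$, where a logarithmic cutoff applies.

\begin{lemma}\label{l:neck1}
Given $0<\tau<L$ and $\eps>0$, there is $c>0$ such that $\int_{B(x,u(x)/2)}K_e\ge c$ whenever $|x|\ge1/c$, $\tau\le u(x)\le L$ and $w(x)\ge\eps$.
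\end{lemma}

\begin{proof}
Otherwise, translates of $u$ converge smoothly to a stable solution $\tilde u$ with $\tilde w(0)\ge\eps$ and $\tilde K_e=0$ near $0$. By unique continuation for $\Delta-\beta'(\tilde u)$, it depends only on two variables. Then $\tilde K=0$ by \eqref{SZ}, so $\tilde u$ depends only on one variable. It is stable as a function on $\R$, and it is not constant by Theorem \ref{t:nondeg}.

Now $\Phi(\tilde u)-(\tilde u')^2$ is a constant in $(0,1)$. So the convex function $\tilde u$ has a minimum, say at $0$, with $\tilde u''(0)>0$. If $\phi(0)=1$ and $\xi=1$ on the support of $\phi$, then
\[
Q(|\tilde u'|\xi+s\phi)=\int(\tilde u')^2(\xi')^2-4s\,\tilde u''(0)+s^2Q(\phi).
\]
This is negative for $s>0$ small and $\xi$ wide enough, a contradiction.
\end{proof}

By a covering argument and \eqref{SZ}, for $R\ge1$,
\begin{equation}\label{bad}
\big|B(x_0,R)\cap\{\tau\le u\le L,\ w\ge\eps\}\big|\le C+\frac C{R^2}\int_{B(x_0,4R)}\rho_e^2\le CR^{n-2}.
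\end{equation}
We have $\Phi\le C\beta$ where $u\le1/2$, and $\Phi\le2|\nabla u|^2$ where $w\le1/2$. So \eqref{basic} and \eqref{bad} give
\begin{equation}\label{vol}
\int_{B(x_0,R)\cap\{u\le L\}}\Phi\le CR^{n-1}.
\end{equation}

Next we derive our main identity. By \eqref{eqpsi} and Bochner's formula,
\[
|D^2\psi|^2=-\tfrac12\Delta w-\nabla\psi\cdot\nabla(bw).
\]
Let $\gamma$ be a smooth function of $\psi$, and let a dot denote $d/d\psi$. We multiply by $\gamma\eta$, with $\eta\in C_c^\infty$, and integrate by parts. Since $\Delta\gamma=\ddot\gamma(1-w)+\dot\gamma bw$, we get
\begin{equation}\label{ident}
\begin{aligned}
\int\gamma|D^2\psi|^2\eta={}&\int\Big[\big(b\dot\gamma-\tfrac12\ddot\gamma\big)w(1-w)+\big(b\gamma-\tfrac12\dot\gamma\big)bw^2\Big]\eta\\
&+\int w\Big[(b\gamma-\dot\gamma)\nabla\psi\cdot\nabla\eta-\tfrac12\gamma\Delta\eta\Big].
\end{aligned}
\end{equation}
Notice that $\dot\Phi=2b\Phi$ and $\dot b=-a$. For $\gamma=\Phi$ the first bracket is $a\Phi w(1-w)$, so \eqref{stabPhi} yields, for every cutoff $\xi$,
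\begin{equation}\label{stabE}
\int\E\xi^2\le\int|\nabla\xi|^2+C+\int|a|\Phi w^2\xi^2+\int\Phi w\big(b|\nabla\xi^2|+|\Delta\xi^2|\big).
\end{equation}
If instead $\dot\gamma=\Phi G$ for some function $G$ of $\psi$, then
\begin{equation}\label{gammaG}
b\dot\gamma-\tfrac12\ddot\gamma=-\tfrac12\Phi\dot G .
\end{equation}
We also record that, by \eqref{eqpsi},
\begin{equation}\label{deep}
\Phi w^2\le C\E\quad\text{on }\{u\le1/2\}.
\end{equation}

\begin{proposition}\label{p:E}
For $0<\tau<L$, $x_0\in\R^n$ and $R\ge1$,
\[
\int_{B(x_0,R)}\E+\int_{B(x_0,R)\cap\{\tau\le u\le L\}}w\le CR^{n-2}.
\]
\end{proposition}

\begin{proof}
We may assume that $L\ge2$, and by \eqref{deep} that $\tau<1/2$ is so small that $|a|\Phi w^2\le\E/2$ on $\{u\le\tau\}$. Let $\xi$ be the standard cutoff, $P=\{\tau\le u\le L\}$, $X=\int\E\xi^2$, and $Y=\int_Pw^2\xi^2$. By \eqref{stabE} and \eqref{vol},
\[
X\le C(Y+R^{n-2}).
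\]
Pick a smooth nonincreasing $G$ with $G=1$ near $-\infty$, $G=0$ on $[L+1,\infty)$, and $\dot G<0$ on $[h^{-1}(\tau),L]$. Let $\gamma=\int_{-\infty}^\psi\Phi G$, so that $0\le\gamma\le C\Phi$. Use \eqref{ident} with $\eta=\xi^2$. By \eqref{gammaG}, \eqref{deep} and \eqref{vol},
\[
\int_Pw(1-w)\xi^2\le C(X+Y+R^{n-2})\le C_1(Y+R^{n-2}).
\]
Where $w\le\eps\le1/2$ we have $w^2\le2\eps w(1-w)$. So by \eqref{bad}, $Y\le2\eps C_1(Y+R^{n-2})+C_\eps R^{n-2}$. For $\eps$ small this gives $X+Y\le CR^{n-2}$. The bound on $w=w(1-w)+w^2$ follows.
\end{proof}

By Proposition \ref{p:E}, \eqref{deep}, \eqref{vol} and Cauchy--Schwarz,
\begin{equation}\label{deepw}
\int_{B_R\cap\{u\le1\}}\Phi w\le CR^{n-3/2}.
\end{equation}

\begin{lemma}\label{l:slope}
If a limit satisfies $U=\theta\,x\cdot e$ on $\{x\cdot e>0\}$, with $\theta>0$, then $\theta=1$.
\end{lemma}

\begin{proof}
Fix $\sigma\in(0,\theta/2)$ and write $R=r_j$. Let $\xi$ be the standard cutoff for $B(x_j,R)$. Let $G$ be piecewise linear, supported in $[1,\sigma R]$, with its only interior corner at $G(2)=1$. The divergence theorem for $wG(u)\xi\nabla u$ gives
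\[
\frac1{\sigma R}\int_{\{2<u<\sigma R\}}w|\nabla u|^2\xi\le\int_{\{1<u<2\}}w\xi+\int_{\{1<u<\sigma R\}}\big(|\nabla w|\xi+|\nabla\xi|\big)|\nabla u| .
\]
By Proposition \ref{p:E}, \eqref{basic} and Cauchy--Schwarz, the right-hand side is at most $CR^{n-2}+C\sqrt\sigma R^{n-1}$. In the limit we get $\theta(1-\theta^2)\le C\sqrt\sigma$, and $\sigma$ is arbitrarily small.
\end{proof}

\begin{lemma}\label{l:neck2}
For $\eps>0$ and $R\ge1$,
\[
\int_{B_R\cap\{u\ge1,\ w\ge\eps\}}u^{-2}\le C+\frac C{R^2}\int_{B_{4R}}\rho_e^2 .
\]
\end{lemma}

\begin{proof}
We claim that $\int_{B(x,u(x)/2)}K_e\ge c\,u(x)^{n-2}$ if $u(x)\ge1$, $w(x)\ge\eps$ and $|x|$ is large. On this ball $u$ is comparable to $u(x)$. So the lemma follows by multiplying the claim by $u(x)^{-n}$, integrating in $x$, and using Fubini and \eqref{SZ}.

Suppose the claim fails along $x_j$. By Lemma \ref{l:neck1}, $r_j=u(x_j)\to\infty$. Take the corresponding limit $U$, and let $O$ be the component of $\{U>0\}$ that contains $0$. By analyticity, $n-2$ directional derivatives of $U$ vanish on $O$. So the Lipschitz function $U\1_O$ depends only on two variables. By \eqref{SZlim} it depends only on one variable, so $U$ is affine on $O$. It is not constant, because then $O=\R^n$, contrary to Corollary \ref{c:nondeg}. So $O$ is a half-space. Since $|\nabla U(0)|^2\le1-\eps$, this contradicts Lemma \ref{l:slope}.
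\end{proof}

\section{The rate of convergence to a wedge}\label{s:decay}

We first observe that wedges are recognized by their density.

\begin{lemma}\label{l:dens}
A nonzero homogeneous limit has density $|B_1|$ if and only if it is a wedge $|x\cdot e|$.
\end{lemma}

\begin{proof}
A wedge has $\chi=1$. Conversely, if the density is $|B_1|$, then $\chi=1$ almost everywhere. If $U(y)=0$, then $\mathcal W(y,r)$ tends to $|B_1|$ both as $r\to0$ and as $r\to\infty$. So $U$ is homogeneous about $y$, hence invariant in the direction of $y$. Thus $\{U=0\}$ is a linear subspace. It is a hyperplane, since otherwise $U$ would be harmonic in $\R^n$. We conclude with Lemma \ref{l:slope}.
\end{proof}

For the rest of this section we assume that one blow-down of $u$ is a wedge. By the lemma, all of them are. We measure the distance to a wedge by
\[
f_e=\Phi(u)-(\partial_eu)^2=\Phi w+\rho_e^2,\qquad A(R)=\frac1R+\min_{|e|=1}R^{-n}\int_{B_R}f_e .
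\]
Then $A(R)\to0$ as $R\to\infty$, and our goal is to prove that $A(R)\le C/R$. The idea is that $w$ is almost harmonic in $\{u>1\}$, and that its only significant boundary values come from the attraction of the two layers, which Proposition \ref{p:E} controls.

By Lemma \ref{l:matrix} below, $(u-1)|D^2u|\le Cw$ on $\{u>1\}$. With the mean value property, this gives, for $0<\sigma<1$ and $R$ large,
\begin{equation}\label{bulk}
|D^2u|\le C_\sigma A(2R)/R\quad\text{on }B_R\cap\{u\ge\sigma R\}.
\end{equation}
For fixed $\eps>0$, we have $u=o(R)$ on $B_{2R}\cap\{w\ge\eps\}$, because the convergence to a wedge is smooth away from its zero set. Also $R^{n-2}A(R)\ge1$. So Lemma \ref{l:neck2} gives
\begin{equation}\label{necks}
\int_{B_{2R}\cap\{u\ge1,\ w\ge\eps\}}u^{-1}=o\big(R^{n-1}A(8R)\big).
\end{equation}

\begin{lemma}\label{l:small}
Fix $0<\tau<L$ and $0<\sigma<1$. As $R\to\infty$,
\begin{align}
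\int_{B_R\cap\{\tau\le u\le L\}}\big(w^2+|D^2\psi|^2\big)&=o(R^{n-2}),\label{smallA}\\
\int_{B_R\cap\{u>1\}}u|D^2u|^2&=o\big(R^{n-1}A(8R)\big),\label{smallB}\\
\int_{B_R\cap\{1<u<\sigma R\}}f_e&\le C\sigma\int_{B_{2R}}f_e+o\big(R^nA(8R)\big).\label{smallC}
\end{align}
The last estimate is uniform in $e$, and $C$ does not depend on $\sigma$.
\end{lemma}

\begin{proof}
By Proposition \ref{p:E} and \eqref{bad}, the integral of $w^2$ in \eqref{smallA} is at most $C\eps R^{n-2}+C_\eps R^{n-2}A(4R)$ for each $\eps>0$. So it is $o(R^{n-2})$.

Set $\ell=2|h^{-1}(\tau)|+9$. We claim that for each $\eps>0$, and when $\tau\le u(x)\le L$,
\begin{equation}\label{three}
\int_{B(x,1)}|D^2\psi|^2\le\eps\int_{B(x,\ell)}|D^2\psi|^2+C_\eps\int_{B(x,\ell)}w^2 .
\end{equation}
Suppose this fails at $x_j$ with $C_\eps=j$, and let $m_j=\|D^2\psi\|_{L^2(B(x_j,\ell))}\le C$. Then $\|w\|_{L^2(B(x_j,\ell))}=o(m_j)$. In particular the Lipschitz function $w$ tends to $0$ uniformly on these balls. Following the gradient flow of $\psi$ from $x_j$, we find a unit ball in $B(x_j,\ell-1)$ on which $u\ge2$, and hence $|D^2\psi|\le Cw$. After subtracting affine functions, the functions $\psi(x_j+\cdot)/m_j$ are bounded in $W^{2,2}(B_\ell)$. By \eqref{eqpsi} their Laplacians tend to $0$ in $L^2$. So a subsequence converges in $W^{2,2}_\loc(B_\ell)$ to a harmonic function whose Hessian vanishes on a ball, but not on $B_1$. This is impossible, and \eqref{three} follows.

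Sum \eqref{three} over a maximal $1$-separated subset of $B_R\cap\{\tau\le u\le L\}$. The balls $B(x,\ell)$ have bounded overlap and lie in a fixed set $\{\tau'\le u\le L'\}$, with $\tau'>0$. So Proposition \ref{p:E} and the bound on $w^2$ give \eqref{smallA}.

By \eqref{smallA} and the coarea formula, there is a regular value $t\in(1,2)$ of $u$ with $\int_{B_{2R}\cap\{u=t\}}w^2|\nabla u|=o(R^{n-2})$. We apply \eqref{rellich} below with this $t$. For $\eps$ small, the part of its first term where $w\le\eps$ is absorbed by the left-hand side. The part of its second term where $w\le\eps$ is at most $C\eps R^{n-1}A(8R)$. On $\{w\ge\eps\}$ both integrands are at most $C/u$, and \eqref{necks} applies. This proves \eqref{smallB} on $\{u\ge3\}$, and the rest is covered by \eqref{smallA}.

Finally, integrating \eqref{slice} below over $t\in(1,\sigma R)$ bounds the part of \eqref{smallC} where $w\le1/2$. The remaining set has measure $o(R^nA(8R))$, by \eqref{necks}.
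\end{proof}

In the next two lemmas we take $R_j\to\infty$, and orthonormal coordinates $x=(x',x_n)$, which may depend on $j$, such that $u_j=R_j^{-1}u(R_j\,\cdot)$ tends to $|x_n|$.

\begin{lemma}\label{l:lin}
Suppose that $1/R_j\le A_j\to0$ and $A(R)\le CA_j$ for all $R\ge R_j$. Set
\[
W_j=A_j^{-1}(w\1_{\{u>1\}})(R_j\,\cdot),\qquad d\mu_j=R_jA_j^{-1}\E(R_jx)\,dx .
\]
Along a subsequence, $\mu_j$ converges weakly to a measure $\mu$ on $\{x_n=0\}$, and $W_j$ converges locally uniformly on $\{x_n\ne0\}$ to a harmonic function $W\ge0$. The function
\[
V(x)=\tfrac\kappa2\big(W(x',x_n)+W(x',-x_n)\big),\qquad x_n>0,
\]
is the Poisson integral of $\mu/2$.
\end{lemma}

\begin{proof}
Proposition \ref{p:E} gives
\begin{equation}\label{mass}
\mu_j(B_t)\le Ct^{n-2}/(R_jA_j)\quad\text{for }t\ge1/R_j,
\end{equation}
so a subsequence converges. By \eqref{smallB}, $\mu$ is supported on $\{x_n=0\}$. Next, $\int_{B_t}W_j\le Ct^n$ for $t\ge1$. Since $\Delta w=-2|D^2u|^2$ on $\{u>1\}$, \eqref{bulk} shows that $\Delta W_j=O(A_j)$ locally on $\{x_n\neq0\}$. This gives the locally uniform convergence. By \eqref{smallC}, used with the best direction $e$ in the larger ball, $W_j\to W$ in $L^1_\loc(\R^n)$.

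We use \eqref{ident} with $\gamma=\int_{-\infty}^\psi\Phi$ and the test function $\eta(\cdot/R_j)$, and divide by $R_j^{n-1}A_j\ge R_j^{n-2}$. The term with $w(1-w)$ vanishes, by \eqref{gammaG}. Observe that $\gamma-u$ is constant on $\{u\ge1\}$, and that $\gamma/\Phi\to1/(2\kappa)$ as $u\to0$.

By \eqref{smallA} and \eqref{smallB}, for each $\tau>0$ the set $\{u\ge\tau\}$ contributes nothing in the limit, either to the left-hand side, or to the term with $w^2$, or to $\mu$. So the left-hand side tends to $\frac1{2\kappa}\int\eta\,d\mu$. The term with $w^2$ tends to $0$, because by \eqref{deep} its integrand is $o(\E)$ as $u\to0$. In the last integral of \eqref{ident}, the set $\{u\le1\}$ is negligible by \eqref{deepw}. We are left with
\[
\frac1{2\kappa}\int\eta\,d\mu=-\int W\Big(\operatorname{sgn}(x_n)\partial_n\eta+\tfrac12|x_n|\Delta\eta\Big).
\]
For $\eta$ even in $x_n$, this reads $\frac12\int\eta\,d\mu=-\int_{\{x_n>0\}}V\Delta(x_n\eta)$. By Green's formula, $\mu/2$ is the boundary measure of the nonnegative harmonic function $V$. So $V$ is the Poisson integral of $\mu/2$ plus a multiple of $x_n$. This multiple vanishes because $\int_{B_t}W\le Ct^n$.
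\end{proof}

The next lemma says that the two layers must move apart logarithmically.

\begin{lemma}\label{l:gap}
Let $D$ be a ball contained in the unit ball of $\R^{n-1}$. For $j$ large there is $x'\in R_jD$ such that
\[
2R_j-u(x',R_j)-u(x',-R_j)\ge\kappa^{-1}\log R_j-C_D .
\]
\end{lemma}

\begin{proof}
Write $R=R_j$. By Proposition \ref{p:E} we can choose $x'\in RD$ with $\int_{-R}^R\E(x',t)\,dt\le C/R$. Let $g(t)=\psi(x',t)$, and let $s$ minimize $g$ on $[-R,R]$. Since $u_j\to|x_n|$ smoothly off $\{x_n=0\}$, we have $s=o(R)$ and $g'(s)=0$. For the same reason, there is a first $d>0$ with $g'(s+d)=1/2$, and $d=o(R)$. By Cauchy--Schwarz,
\[
\tfrac14\Phi(h(g(s)))\le d\int_s^{s+d}\Phi(h(g))(g'')^2\le Cd/R .
\]
So $g(s)\le1$, and \eqref{exp} yields $-2\kappa g(s)\ge\log(R/d)-C$. Since $|g'|\le1$, and $g'\le1/2$ on $[s,s+d]$,
\[
2R-g(R)-g(-R)\ge\frac d2-2g(s)\ge\frac{\log R}\kappa+\Big(\frac d2-\frac{\log d}\kappa\Big)-C .
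\]
The parenthesis is bounded from below.
\end{proof}

\begin{proposition}\label{p:decay}
We have $A(R)\le C/R$ for $R\ge1$.
\end{proposition}

\begin{proof}
Suppose that $S_jA(S_j)\to\infty$. Let $R_j$ maximize $A(R)\min(R/S_j,1)$ on $[1,\infty)$, and set $A_j=A(R_j)$. Then $R_jA_j\to\infty$, so $R_j\to\infty$ and $A_j\to0$. Moreover
\begin{equation}\label{doubling}
A(R)\le A_j\max(1,R_j/R)\quad\text{for }R\ge1 .
\end{equation}
Lemma \ref{l:lin} applies. By \eqref{mass}, $\mu=0$, hence $W=0$. Thus $1-|\nabla u_j|^2=o(A_j)$ locally uniformly on $\{x_n\ne0\}$. By \eqref{bulk}, $D^2u_j=O(A_j)$ there. After rotating the coordinates by angles that tend to $0$, we get, locally uniformly,
\begin{equation}\label{tilt}
\begin{aligned}
\nabla u_j&=e_n+O(A_j)&&\text{on }\{x_n>0\},\\
\nabla u_j&=(\omega_j,-1)+O(A_j+|\omega_j|^2)&&\text{on }\{x_n<0\},
\end{aligned}
\end{equation}
for some $\omega_j\in\R^{n-1}$ with $\omega_j\to0$. We need to show that the two sides are parallel to a high precision.

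Let $Z=x\cdot\nabla u-u$, so that $|\nabla Z|\le|x||D^2u|$. Let $\zeta(R)$ be the supremum of $|Z|$ on $\overline B_R\cap\{u\ge|x|/2\}$. For $R$ large, a point with $R<|x|\le2R$ and $u(x)\ge|x|/2$ is joined to a point of $\partial B_R$ on the axis of the approximating wedge by a segment in $\{u\ge R/4\}$. So $\zeta(2R)\le\zeta(R)+CRA(4R)$, by \eqref{bulk}. With \eqref{doubling},
\[
\zeta(2R_j)\le C+CR_j\sum_{i\ge0}2^{-i}\min(1,2^iA_j)\le CR_jA_j\log(1/A_j).
\]
Together with \eqref{tilt}, this shows that for $|x'|\le1$,
\[
2-u_j(x',1)-u_j(x',-1)=-\omega_j\cdot x'+O\big(|\omega_j|^2+A_j\log(1/A_j)\big).
\]
Along a subsequence, there is a fixed ball $D$ on which $\omega_j\cdot x'\ge|\omega_j|/5$. By Lemma \ref{l:gap} the left-hand side is positive somewhere in $D$. Hence $|\omega_j|\le CA_j\log(1/A_j)$.

It follows that, for each $\sigma>0$, $f_{e_n}=o(A_j)$ uniformly on $B_{R_j}\cap\{u\ge\sigma R_j\}$. Let $e$ be the direction that realizes $A(2R_j)$. By the first line of \eqref{tilt}, we may choose its sign so that $|e-e_n|^2\le CA_j$. So $\int_{B_{2R_j}}f_{e_n}\le CR_j^nA_j$. We use \eqref{smallC} on $\{1<u<\sigma R_j\}$ and \eqref{vol} on $\{u\le1\}$, and get
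\[
A_j\le\frac1{R_j}+R_j^{-n}\int_{B_{R_j}}f_{e_n}\le\frac C{R_j}+C\sigma A_j+o(A_j).
\]
For $\sigma$ small, this contradicts $R_jA_j\to\infty$.
\end{proof}

\section{A Hardy inequality for the interaction of two layers}\label{s:hardy}

We can now exclude the wedge. Lemma \ref{l:gap} forces the measure $\mu$ to be, on average, at least a definite multiple of $|x'|^{-1}dx'$. Stability gives an upper bound of the same form, and it remains to compare the two constants.

\begin{theorem}\label{t:wedge}
Assume \eqref{H1} and \eqref{H2}, and let $3\le n\le9$. If $u$ is a solution in $\R^n$ which is stable outside a compact set, then no blow-down of $u$ is a wedge.
\end{theorem}

\begin{proof}
Suppose otherwise. By Remark \ref{r:interface} the interface is unbounded, so the previous sections apply. By Proposition \ref{p:decay} and \eqref{bulk}, $|D^2u|\le C|x|^{-2}$ on $\{u\ge|x|/4\}$ for $|x|$ large. Summing over dyadic annuli, we see that $\nabla u$ has a limit at infinity on each of the two sides. So the blow-down is unique, say $|x_n|$, and
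\begin{equation}\label{cones}
|\nabla u\mp e_n|\le C/|x|\quad\text{on }\{\pm x_n\ge|x'|\}.
\end{equation}
Set $\varphi(R)=2R-u(Re_n)-u(-Re_n)$. By \eqref{cones} and Lemma \ref{l:gap}, for $R$ large,
\[
\varphi'(R)=\tfrac12\big(w(Re_n)+w(-Re_n)\big)+O(R^{-2}),\qquad\kappa\varphi(R)\ge\log R-C .
\]
Fix $T>2$. In what follows, $C$ does not depend on $T$. The lower bound on $\varphi$ gives $R_j\to\infty$ such that $\kappa\varphi(TR_j)-\kappa\varphi(R_j)\ge\log T-1$. Apply Lemma \ref{l:lin} with $A_j=1/R_j$, and set $\nu=\mu/2$. Then
\[
\int_1^TV(te_n)\,dt\ge\log T-1 .
\]
The Poisson kernel is $c_nt(|x'|^2+t^2)^{-n/2}$, where $c_n=\Gamma(n/2)\pi^{-n/2}$. By \eqref{mass}, $\nu(B_r)\le Cr^{n-2}$ for all $r$. Therefore
\begin{equation}\label{lower}
\begin{aligned}
\log T-1&\le\frac{c_n}{n-2}\int\Big[(|x'|^2+1)^{1-\frac n2}-(|x'|^2+T^2)^{1-\frac n2}\Big]d\nu\\
&\le\frac{c_n}{n-2}\int_{\{1\le|x'|\le T\}}|x'|^{2-n}d\nu+C .
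\end{aligned}
\end{equation}

Next we apply \eqref{stabE} to $\xi(\cdot/R_j)$ and divide by $R_j^{n-2}$. The term with $|a|$ tends to $0$. Indeed, its part on $\{u\le\tau\}$ is at most $C\tau$, by \eqref{deep} and Proposition \ref{p:E}, and \eqref{smallA} applies to the rest. The last term tends to $0$ by \eqref{deepw} and because $A(R)\to0$. So $\int\xi^2d\mu\le\int|\nabla\xi|^2$ for $\xi\in C_c^\infty(\R^n)$. By reflection and approximation,
\begin{equation}\label{hardy}
\int\xi^2d\nu\le\int_{\{x_n>0\}}|\nabla\xi|^2
\end{equation}
for every compactly supported Lipschitz function $\xi$ on $\{x_n\ge0\}$.

Let $\Xi$ be the Poisson integral of $|x'|^{1-n/2}$. It is homogeneous of degree $1-n/2$. By the classical formula for the half-Laplacian of a power, $-\partial_n\Xi=H_n|x'|^{-n/2}$ on $\{x_n=0\}$, where
\[
H_n=\frac{2\,\Gamma(n/4)^2}{\Gamma((n-2)/4)^2}.
\]
Take $\xi=\eta\Xi$ in \eqref{hardy}, where $0\le\eta\le1$, $\eta=1$ on $\{1\le|x|\le T\}$, $\eta$ is supported in $\{1/2\le|x|\le2T\}$, and $|\nabla\eta|\le C/|x|$. We get
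\[
\int_{\{1\le|x'|\le T\}}|x'|^{2-n}d\nu\le H_n\int\eta^2|x'|^{1-n}dx'+\int_{\{x_n>0\}}\Xi^2|\nabla\eta|^2\le H_n|\mathbb S^{n-2}|\log T+C .
\]
We compare with \eqref{lower} and let $T\to\infty$. This yields
\[
H_n\ge\lambda_n:=\frac{n-2}{c_n|\mathbb S^{n-2}|}=\frac{\sqrt\pi\,\Gamma((n-1)/2)}{\Gamma((n-2)/2)}.
\]
The values, rounded to two decimals, are
\[
\begin{array}{c|cccccccc}
n&3&4&5&6&7&8&9&10\\ \hline
H_n&0.23&0.64&1.09&1.57&2.06&2.55&3.04&3.53\\
\lambda_n&1.00&1.57&2.00&2.36&2.67&2.95&3.20&3.44
\end{array}
\]
so $H_n<\lambda_n$ for $3\le n\le9$. This contradiction proves the theorem.
\end{proof}

\section{One-dimensional symmetry}\label{s:sym}

With the wedge out of the way, we can follow the dimension reduction that is used for minimizers and almost-minimizers (see \cite[Section 8]{DET}). We call $(x\cdot e)_+$, with $|e|=1$, a half-plane solution.

\begin{defn}\label{d:n*}
A stable cone in $\R^m$, $m\ge2$, is a nonzero homogeneous Lipschitz function $V\ge0$ with the following properties. It is harmonic in $\{V>0\}$. Away from the origin, this set lies locally on one side of a smooth hypersurface, on which $|\nabla V|=1$. Finally,
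\begin{equation}\label{CJK}
\int_{\partial\{V>0\}}H\phi^2\le\int_{\{V>0\}}|\nabla\phi|^2\quad\text{for }\phi\in C_c^1(\R^m\setminus\{0\}),
\end{equation}
where $H=-D^2V(\nabla V,\nabla V)$. We let $n^*$ be the smallest $m$ for which some stable cone is not a half-plane solution.
\end{defn}

Recall that $5\le n^*\le7$, and that $n^*=7$ by \cite{O}. We use two more results. The first says that a viscosity solution of the one-phase problem which lies between $(x_n-\eps)_+$ and $(x_n+\eps)_+$ in $B_1$, with $\eps$ small, has a smooth graph for its free boundary in $B_{1/2}$ (see \cite{D} and \cite{KN}). The second is the theorem of Audrito and Serra \cite{AS} on asymptotically flat critical points, which we use in this form: if $u$ is a solution and, for some $R_j\to\infty$, $R_j^{-1}u(R_j\,\cdot)\to(x\cdot e)_+$ locally uniformly in $\R^n$ and $u(R_j\,\cdot)\to0$ locally uniformly in $\{x\cdot e<0\}$, then $u$ is planar.

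Let $\mathcal C$ be the set of nonzero homogeneous limits of $u$ with density smaller than $|B_1|$. By the monotonicity of $\mathcal W$ and Corollary \ref{c:nondeg}, the blow-ups of $U\in\mathcal C$ at points of $\partial\{U>0\}$ lie in $\mathcal C$.

\begin{lemma}\label{l:cones}
Suppose that some element of $\mathcal C$ is not a half-plane solution. Among these, let $U$ depend on the smallest number $m$ of variables, after a rotation. Then $U$ is a stable cone in $\R^m$, and so $m\ge n^*$.
\end{lemma}

\begin{proof}
By Lemmas \ref{l:slope} and \ref{l:dens}, $m\ge2$. We check that $U$ is a viscosity solution. It is a supersolution because $|\nabla U|\le1$. Suppose that $\phi_+$ touches $U$ from above at a point $y\in\partial\{U>0\}$, where $\phi$ is smooth. A blow-up at $y$ is nonzero and at most $(\nabla\phi(y)\cdot x)_+$. So it has the form $\theta(x\cdot e)_+$, with $\theta=1$ by Lemma \ref{l:slope}. Thus $|\nabla\phi(y)|\ge1$, as needed.

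View $U$ as a function on $\R^m$. Its blow-ups at free boundary points other than $0$ depend on fewer variables, so they are half-plane solutions. By Corollary \ref{c:nondeg}, $U$ is flat near these points, and so its free boundary is smooth there.

By using product cutoffs, \eqref{SZlim} holds in $\R^m$. If $\phi$ vanishes near the critical points of $U$ in $\{U>0\}$, we take $\xi=\phi/|\nabla U|$ on $\{U>0\}$, and an integration by parts turns \eqref{SZlim} into \eqref{CJK}. The critical set of a nonconstant harmonic function has zero capacity, and here it stays away from the smooth free boundary. So \eqref{CJK} holds for every $\phi$.
\end{proof}

\begin{theorem}\label{t:main}
Assume \eqref{H1} and \eqref{H2}, and let $3\le n<n^*$. Every solution in $\R^n$ which is stable outside a compact set and has an unbounded interface is planar.
\end{theorem}

\begin{proof}
By Corollary \ref{c:nondeg}, Lemma \ref{l:dens} and Theorem \ref{t:wedge}, the blow-downs of $u$ lie in $\mathcal C$. By Lemma \ref{l:cones} they are half-plane solutions. Corollary \ref{c:nondeg} provides the second hypothesis of the theorem of Audrito and Serra.
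\end{proof}

\begin{corollary}\label{c:stable}
If $n<n^*$, every stable solution in $\R^n$ is constant or planar.
\end{corollary}

\begin{proof}
Adding variables preserves stability, so we may assume that $n\ge3$. Then apply Remark \ref{r:interface} and Theorem \ref{t:main}.
\end{proof}

\begin{corollary}\label{c:mono}
If $n\le n^*$, every solution in $\R^n$ with $\partial_nu>0$ is planar.
\end{corollary}

\begin{proof}
Since $\partial_nu$ is a positive solution of the linearized equation, $u$ is stable. So we may assume that $n=n^*$. As above, a blow-down $U$ lies in $\mathcal C$, and it is enough to show that it is a half-plane solution. Suppose not. By Lemma \ref{l:cones}, $U$ is a stable cone which is invariant in no direction.

If $|\nabla U|\equiv1$ on a component of $\{U>0\}$, that component is a half-space. The rest of $U$ is then a multiple of the opposite half-plane solution, so $U$ depends on one variable, which is excluded. Hence $H>0$, by Hopf's lemma applied to $|\nabla U|^2$.

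Now $f=\partial_nU\ge0$ is harmonic and homogeneous of degree $0$, and its inner normal derivative on the free boundary is $-Hf$. Integrating $\Delta f=0$ over $\{U>0\}\cap\partial B_1$, we see that the integral of $Hf$ on the boundary of this set vanishes. So $f=0$ on the free boundary, and hence everywhere. Thus $U$ is invariant in the direction $e_n$, a contradiction.
\end{proof}

\section{Two estimates on harmonic functions}\label{s:harm}

We are left with the estimates on $\{u>1\}$ that were used in Section \ref{s:decay}. They do not depend on stability. The first one comes from a maximum principle for tensors.

\begin{lemma}\label{l:matrix}
Let $v\ge0$ be $1$-Lipschitz on $\R^n$ and harmonic on $\{v>0\}$. Then
\[
vD^2v\ge-\tfrac12(1-|\nabla v|^2)I\quad\text{on }\{v>0\}.
\]
Since $D^2v$ has zero trace, $v|D^2v|\le C(1-|\nabla v|^2)$. In particular $(u-1)|D^2u|\le Cw$ on $\{u>1\}$.
\end{lemma}

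\begin{proof}
The matrix $M=vD^2v+\frac12(1-|\nabla v|^2)I$ is invariant under the natural dilations. It is bounded, because $v$ is harmonic in $B(x,v(x))$. Suppose that the infimum $m$ of its smallest eigenvalue is negative. We rescale along a minimizing sequence and pass to the limit. So we may assume that $v$ is harmonic in $B_1$, $v(0)=1$, $N=M-mI\ge0$ in $B_1$, and $N(0)e=0$ for a unit vector $e$.

Write $p=\nabla v(0)$ and $S=D^2v(0)$. Then $S(e,e)\le m<0$ and $N(0)=S-S(e,e)I$. At the origin,
\[
\partial_kN_{ij}=p_kS_{ij}+v_{ijk}-(Sp)_k\delta_{ij},\qquad\Delta N(e,e)=2v_{eep}-|S|^2 .
\]
Since $N(e,e)$ is minimal at $0$, $\partial_pN(e,e)=0$. This means that
\[
v_{eep}=S(p,p)-|p|^2S(e,e)=N(p,p).
\]
Also $\partial_eN(e,p)=v_{eep}$. Let $X=e-(x\cdot e)p$. The function $N(X,X)$ is nonnegative and vanishes at $0$. So its Laplacian at $0$ satisfies
\[
0\le\Delta N(e,e)-4\partial_eN(e,p)+2N(p,p)=-|S|^2<0,
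\]
which is absurd.
\end{proof}

\begin{lemma}
Let $t>1$ be a regular value of $u$, $v=(u-t)_+$, and $R\ge1+u(0)$. If $\xi$ is the standard cutoff for $B_R$, then
\begin{gather}
\int v|D^2u|^2\xi\le C\int vw|D^2u|^2\xi+\frac CR\int_{B_{2R}\cap\{u>1\}}w^2+\int_{\{u=t\}}w^2|\nabla u|\xi,\label{rellich}\\
\int_{\{u=t\}}f_e|\nabla u|\xi\le\frac CR\int_{B_{2R}}f_e .\label{slice}
\end{gather}
\end{lemma}

\begin{proof}
For a smooth function $g$, Green's formula on $\{u>t\}$ says that
\begin{equation}\label{green}
\int v\xi\,\Delta g=\int_{\{u=t\}}g|\nabla u|\xi+\int_{\{u>t\}}g\,(2\nabla u\cdot\nabla\xi+v\Delta\xi).
\end{equation}
The last parenthesis is $O(1/R)$. On $\{u>1\}$ the function $f_e=1-(\partial_eu)^2$ is superharmonic, and this gives \eqref{slice}.

Write $S=D^2u$. Since $\Delta w^2=2|\nabla w|^2-4w|S|^2$, formula \eqref{green} with $g=w^2$ shows that $\int v|\nabla w|^2\xi$ is at most the right-hand side of \eqref{rellich}. To recover the full Hessian we use a Rellich identity. Set $X=v^2\nabla u$ and $Y=|S|^2X-2S^2X$. Because $u$ is harmonic and $\nabla w=-2S\nabla u$,
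\[
\Div Y=|S|^2\Div X-2\operatorname{tr}(S^2DX)=2v(1-w)|S|^2-v|\nabla w|^2-2v^2\operatorname{tr}S^3 .
\]
By Lemma \ref{l:matrix}, $v|S|\le Cw$. So $|Y|\le Cw^2$ and $v^2|\operatorname{tr}S^3|\le Cvw|S|^2$. We integrate against $\xi$ and get \eqref{rellich}.
\end{proof}

\end{document}
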